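\documentclass[12pt, reqno]{amsart}

\usepackage[top=25mm, bottom=20mm, left=24mm, right=24mm]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def \le {\leqslant} \def \ge {\geqslant}
\def \bA {\mathbb A} \def \bC {\mathbb C} \def \bF {\mathbb F}
\def \bP {\mathbb P} \def \bQ {\mathbb Q} \def \bR {\mathbb R} \def \bZ {\mathbb Z}
\def \bof {\mathbf f} \def \bog {\mathbf g}
\def \cA {\mathcal A} \def \cE {\mathcal E} \def \cM {\mathcal M} \def \cO {\mathcal O}
\def \cR {\mathcal R} \def \cS {\mathcal S} \def \cT {\mathcal T} \def \cX {\mathcal X}
\def \Del {\Delta} \def \eps {\varepsilon}
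\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Van}{Van}

\begin{document}
\title[Distinct discriminants via bend-and-break]{Distinct discriminants of random polynomials via bend-and-break}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
How many different discriminants do the polynomials of a given degree and height have? For $n \ge 35$, we show that the monic integer polynomials of degree $n$ and height at most $B$ have asymptotically $c_n B^n$ distinct discriminants and $c_n' B^n$ distinct quadratic resolvent fields, where $c_n, c_n' > 0$. This follows from a correlation version of the square discriminant problem that underlies Van der Waerden's conjecture: for every $j$, almost all square values of $\Del(f_1) \cdots \Del(f_j)$ with $j$ even are accounted for by changes of variable. We deduce a Gaussian law for sums of the function field M\"obius function over integer polynomials. We also show, for $n \ge 41$, that $\gg X^{1/2 + 1/(n-1)}$ quadratic fields of absolute discriminant at most $X$ have an $A_n$-extension unramified at all finite primes.

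The arithmetic input is the recent uniform Bombieri--Lang theorem. We use bend-and-break to pass from varieties with many points to large families of pencils with even monodromy, and we bound those families by Castelnuovo's method.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Discriminants of random polynomials}

Fix an integer $n$, and consider the polynomials
\begin{equation}
\label{monic}
f(X) = X^n + a_1 X^{n-1} + \cdots + a_n \in \bZ[X], \qquad |a_1|, \ldots, |a_n| \le B.
\end{equation}
Write $\Del(f)$ for the discriminant of $f$ and $G_f$ for its Galois group. By Hilbert's irreducibility theorem, $G_f = S_n$ for all but $o(B^n)$ of them. In that case the splitting field has exactly one quadratic subfield, the \emph{quadratic resolvent} $\bQ(\sqrt{\Del(f)})$.

The hardest case of Van der Waerden's problem on Galois groups \cite{vdW1936} is to bound how often this resolvent collapses to $\bQ$. Anderson, Chow, Dietmann, Hokken, Koymans, Lemke Oliver, Sawin and Shusterman \cite{Eight} proved the strong form of Van der Waerden's conjecture for $n \ge 40$ by showing that this happens $O(B^{n-1-\delta})$ times. That is a statement about one square class. Here we study all square classes together, and determine asymptotically how many of them occur.

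Let $D_n(B)$ be the number of distinct integers $\Del(f)$, and let $Q_n(B)$ be the number of distinct fields $\bQ(\sqrt{\Del(f)})$, as $f$ ranges over \eqref{monic}.

\begin{thm}
\label{intro-main}
For each $n \ge 35$ there are constants $c_n, c_n' > 0$ such that
\[
D_n(B) \sim c_n B^n \qquad \text{and} \qquad Q_n(B) \sim c_n' B^n \qquad (B \to \infty).
\]
\end{thm}

The proof identifies the constants. Up to $o(B^n)$, the quantity $D_n(B)$ is the number of classes of polynomials \eqref{monic} under the substitutions $X \mapsto \pm X + c$, and $Q_n(B)$ is the number of classes under $X \mapsto \lambda X + c$, where $\lambda \in \bQ^\times$ and $c \in \bQ$. Thus a typical polynomial can be recovered, up to these substitutions, from the square class of its discriminant.

\subsection{Square products and the main result}

For $\gamma = \bigl(\begin{smallmatrix} a & b \\ c & d \end{smallmatrix}\bigr)$, put
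\[
f^\gamma(X) = (cX+d)^n f\Bigl(\frac{aX+b}{cX+d}\Bigr).
\]
We call two rational polynomials $f,g$ of degree $n$ \emph{equivalent} if $g = \lambda f^\gamma$ for some $\lambda \in \bQ^\times$ and $\gamma \in \GL_2(\bQ)$. Then $\Del(g) = \lambda^{2n-2} (\det \gamma)^{n(n-1)} \Del(f)$, so $\Del(f)\Del(g)$ is a square. For even $j$, matching up equivalent polynomials therefore produces $\gg B^{jn/2}$ square values of $\Del(f_1) \cdots \Del(f_j)$. Our main estimate says that there are far fewer square values of any other kind.

Let $N_{n,j}(B)$ count the $j$-tuples of pairwise inequivalent polynomials $f_1, \ldots, f_j$ as in \eqref{monic}, each with Galois group $A_n$ or $S_n$, such that $\Del(f_1) \cdots \Del(f_j)$ is a square.

\begin{thm}
\label{MainThm}
For $n \ge 12$ and $j \ge 1$, we have
\[
N_{n,j}(B) \ll_{n,j} B^{j(4n+11)/9 + 4/3}.
\]
In particular, $N_{n,j}(B) = o(B^{jn/2})$ whenever $n \ge 35$ and $j \ge 2$.
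\end{thm}

The sieve in \cite{Eight} is driven by cancellation in the M\"obius function $\mu_q$ of $\bF_q[X]$. This is linked to discriminants by Pellet's formula $\mu_q(f) = (-1)^n \bigl(\frac{\Del(f)}{q}\bigr)$, valid for odd primes $q$. Theorem~\ref{MainThm} shows that, once repetitions are removed, these signs add up like independent coin tosses for a typical large prime.

\begin{cor}
\label{Gauss}
Let $n \ge 35$. Among the polynomials \eqref{monic} with Galois group $S_n$, choose one for each quadratic resolvent that occurs, and call the resulting set $\cR(B)$. For fixed $B$, the quantity
\[
(\# \cR(B))^{-1/2} \sum_{f \in \cR(B)} \mu_q(f)
\]
has a limiting distribution as $q$ runs over the primes. As $B \to \infty$, this distribution converges to the standard Gaussian.
\end{cor}

Theorem~\ref{MainThm} rests on an estimate for pencils of complex polynomials. Write $P_n$ for the space of complex polynomials of degree at most $n$. We extend $\Del$ to $P_n$ as the discriminant of binary $n$-ic forms.

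\begin{defn}
\label{def:asym}
A tuple $\bof = (f_1, \ldots, f_j)$ of separable complex polynomials of degree $n$ is \emph{asymmetric} if no M\"obius transformation takes five roots of some $f_i$ to roots of some $f_l$, except for the identity when $i = l$. For such a tuple, put
\[
\cM(\bof) = \Bigl\{ \bog \in P_n^j : \prod_{i \le j} \Del(f_i + t g_i) \text{ is a square in } \bC[t] \Bigr\}.
\]
\end{defn}

Asymmetry is a Zariski open condition, and $\cM(\bof)$ is a closed cone.

\begin{thm}
\label{PencilMain}
If $n \ge 12$ and $\bof$ is asymmetric, then $\dim \cM(\bof) \le j(n+5)/3$.
\end{thm}

Some hypothesis on $\bof$ is needed. If $j=2$ and $f_1 = f_2$, then $\cM(\bof)$ contains the diagonal, which has dimension $n+1$.

\subsection{History and the square-root barrier}

Bhargava \cite{Bha2025} proved that $O(B^{n-1})$ of the polynomials \eqref{monic} have $G_f \ne S_n$, and \cite{Eight} saved a further power for the irreducible ones. Very recently, Ben-Porath \cite{BP} applied the uniform Bombieri--Lang theorem of Alp\"oge et al.\ to bound the number of irreducible exceptions by $O(B^{\lceil n/2 \rceil + 1})$. His paper is the closest to ours, and we use his counting method.

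Ben-Porath's argument saves about half of the exponent. For the product $fg$, which has degree $2n$, it suggests a bound of the shape $B^{n + O(1)}$ for the number of pairs with $\Del(f) \Del(g)$ square. This is at least as large as the contribution from equivalent pairs. Theorem~\ref{intro-main} requires us to go past this square-root barrier, by an argument that can tell equivalent pairs from the rest.

Distinct discriminants and quadratic resolvents were studied by Shparlinski \cite{Shp2010} for trinomials, and by Dietmann, Ostafe and Shparlinski \cite{DOS} for general polynomials. Those papers give lower bounds by bounding the largest multiplicity of a value. Kedlaya \cite{Ked2012} constructed $\gg X^{1/(n-1)}$ quadratic fields of absolute discriminant at most $X$ with an unramified $A_n$-extension. Bhargava, Shankar and Wang \cite{BSW} obtained $\gg X^{1/2 + 1/(n-1)}$ such extensions, but there a quadratic field is counted once for each extension it has. In \S \ref{nm} we obtain the same exponent for distinct quadratic fields. Corollary~\ref{Gauss} is in the spirit of the random Chowla theorem of Klurman, Shkredov and Xu \cite{KSX}, which concerns polynomials in one variable.

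\subsection{Methods}

Following \cite{BP}, we bound the number of points on a subvariety $Y$ of
\[
y^2 = \Del(f_1) \cdots \Del(f_j)
\]
in terms of its Fujita invariant $a$. Put $r = \dim Y$. A version of Ben-Porath's invariant differential form shows that $a + r \le jn + O(j)$. So $a$ can be close to $jn/2$ only if it is also close to $r$.

It is a familiar principle of adjunction theory that a variety with $a > (r+1)/2$ is covered by lines. We apply this to linear sections of $Y$, using the optimal bend-and-break theorem of Jovanovic, Lehmann and Riedl \cite{JLR}. The result is a family of lines through a general point of $Y$, of dimension about $2a - r$. Theorem~\ref{PencilMain} then gives $2a - r \le jn/3 + O(j)$. Adding the two inequalities gives $a \le 4jn/9 + O(j)$.

To prove Theorem~\ref{PencilMain}, we view a line as a tuple of rational functions $g_i/f_i$. The square condition forces their critical points to share critical values. A tangent vector to a family of such tuples is then a function that takes equal values at the corresponding points. This property is preserved by multiplication. We can therefore play an upper bound for the space of products against Castelnuovo's lower bound, which we adapt to a curve with $j$ components. Asymmetry is used exactly to keep these components distinct and birationally embedded.

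\subsection{What remains open}

The exponent in Theorem~\ref{MainThm} is unlikely to be optimal. When $j = 1$ it is $(4n+23)/9$, whereas Ben-Porath \cite[Conjecture 1.5]{BP} predicts $n/4 + O(1)$, matching the lower bound of Bary-Soroker, Ben-Porath and Matei \cite{BBM}. We do not prove that conjecture, and Theorem~\ref{intro-main} does not cover small degrees.

All of our counting results depend on Theorem~\ref{UBL} below. According to \cite[Remark 2.17]{BP}, its proof is at present available as a Lean formalisation. Theorem~\ref{PencilMain} and the other geometric statements are independent of it.

\subsection*{Notation}

The height of a polynomial is the largest absolute value of a coefficient. The symbols $\ll$, $O(\cdot)$ and $o(\cdot)$ have their usual meanings, and implied constants may depend on $n$ and $j$. For an effective divisor $Z$ on $\bP^1$, we write $\mathscr L(Z)$ for the space of rational functions with poles bounded by $Z$, which has dimension $\deg Z + 1$.

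\subsection*{Organisation}

Section \ref{slicing} collects what we need about linear sections. In \S \ref{passage} we reduce Theorem~\ref{MainThm} to a geometric proposition, and deduce Theorem~\ref{intro-main} and Corollary~\ref{Gauss}. The proposition is derived from Theorem~\ref{PencilMain} in \S \ref{sec:Fujita}, and that theorem is proved in \S \ref{sec:pencils}. Section \ref{nm} treats polynomials that need not be monic.

\section{Slicing by hyperplanes}
\label{slicing}

Let $V$ be a smooth complex projective variety, and let $\varphi \colon V \to \bP^m$ be a morphism that is generically finite onto its image. The divisor class $L = \varphi^* \cO(1)$ is big and base point free. The \emph{Fujita invariant} is
\[
a(V) = \inf \{ t \in \bR : K_V + tL \text{ is pseudo-effective} \}.
\]
If $Y$ is an irreducible affine variety with a finite morphism $\pi \colon Y \to \bA^m$, then we put $a(Y) = a(V)$, where $V$ is a smooth projective model of $Y$ on which $\pi$ extends to a morphism to $\bP^m$.

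We quote the uniform Bombieri--Lang theorem in the form given in \cite[Theorem 2.16]{BP}.

\begin{thm}[Alp\"oge et al.]
\label{UBL}
For each $d$ there is a constant $C_d$ with the following property. Let $N \le d$, and let $X \subseteq \overline{\bQ}^N$ be defined by polynomials of degree at most $d$. Then $X \cap \bQ^N$ is covered by at most $C_d$ irreducible closed subsets of $X$. Each is defined by polynomials of degree at most $C_d$, and each is either a point or not of general type.
\end{thm}

We use it only through the following consequence.

\begin{lemma}[Ben-Porath]
\label{lCount}
Let $Y$ be a geometrically irreducible affine variety over $\bQ$ of dimension $r \ge 1$, with a finite morphism $\pi \colon Y \to \bA^m$ over $\bQ$. Let $k$ be a positive integer such that $k \ge r$ or $k > a(Y)$. Then there is a proper closed subset $E \subset Y$, defined over $\bQ$, such that
\[
\# \{ P \in Y(\bQ) \setminus E : \pi(P) \in \bZ^m \cap [-B,B]^m \} \ll_{Y,\pi} B^k.
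\]
\end{lemma}

\begin{proof}
If $k \ge r$, use Noether normalisation. Otherwise take $k$ general integral linear forms in the coordinates of $\pi$. The geometric generic fibre of the resulting map $Y \to \bA^k$ is irreducible by Bertini's theorem. It is of general type by adjunction, since $K_V + kL$ is big. Under these hypotheses the stated bound is \cite[Proposition 3.6]{BP}.
\end{proof}

Next we check that a hyperplane section costs at most $1$ in the Fujita invariant.

\begin{lemma}
\label{lSection}
Suppose that $\dim V \ge 2$ and $a(V) > 2$. If $V_1$ is the preimage of a general hyperplane, then $a(V_1) \ge a(V) - 1$.
\end{lemma}

\begin{proof}
By Bertini's theorem, $V_1$ is smooth and irreducible, and it maps generically finitely onto its image. Fix a rational number $t$ with $2 < t < a(V)$, and write $tL$, up to $\bQ$-linear equivalence, as the boundary of a klt pair. As $K_V + tL$ is not pseudo-effective, \cite[Corollary 1.3.3]{BCHM} provides a birational contraction $V \dashrightarrow V'$ and a Mori fibre space $V' \to T$. Here $V'$ is $\bQ$-factorial and klt, and $-(K_{V'} + tL')$ is ample over $T$, where $L'$ is the pushforward of $L$. Since $L'$ is big and the relative Picard number is $1$, the class $L'$ is also ample over $T$.

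The general fibre $F$ has dimension at least $2$. Indeed, if it were a curve then it would be a smooth rational curve in the smooth locus, and we would have $2 = -K_{V'} \cdot F > t L' \cdot F \ge t$.

Let $S \subset V'$ be the transform of $V_1$, and let $S^\nu$ be its normalisation. As $S \sim L'$, the map $S^\nu \to T$ is surjective with fibres of positive dimension. Let $C$ be a general complete intersection curve in a component of a general fibre. These curves cover $S^\nu$. They avoid its singular locus and the indeterminacy locus of $S^\nu \dashrightarrow V_1$. The different is effective \cite[\S 4.1]{Kol}, so
\[
K_{S^\nu} \cdot C \le (K_{V'} + L') \cdot C < (1-t) L' \cdot C.
\]
Let $C_1 \subset V_1$ be the image of $C$. Near $C$, the map $S^\nu \dashrightarrow V_1$ is a birational morphism of smooth varieties, so $K_{V_1} \cdot C_1 \le K_{S^\nu} \cdot C$. Intersecting with a second general member of the linear system shows that $L \cdot C_1 \le L' \cdot C$. Hence $(K_{V_1} + (t-1)L) \cdot C_1 < 0$. The curves $C_1$ cover $V_1$, so $a(V_1) \ge t-1$. Now let $t$ tend to $a(V)$ along a sequence; a very general $V_1$ works for all terms at once. The same then holds for a general $V_1$, because the Fujita invariant is constant in smooth families by invariance of plurigenera for klt pairs. (Only the very general case is used below.)
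\end{proof}

We recall the optimal form of bend-and-break \cite[Theorem 1.1]{JLR}, in the smooth case. Let $W$ be a smooth projective variety, $L$ a nef divisor on $W$, and $C \subset W$ an irreducible curve with $K_W \cdot C < 0$. Then each point of $C$ lies on a rational curve $R$ such that
\begin{equation}
\label{eBB}
L \cdot R \le (\dim W + 1) \frac{L \cdot C}{-K_W \cdot C}.
\end{equation}

\begin{lemma}
\label{lLines}
Put $r = \dim V$, and let $s$ be an integer with $0 \le s \le r-1$ and $s < 2a(V) - r - 1$. Consider the irreducible variety of pairs $(p, \Lambda)$, where $p \in V$ and $\Lambda \subseteq \bP^m$ is a linear subspace of codimension $s$ through $\varphi(p)$. For a Zariski dense set of such pairs, there is a rational curve through $p$ that $\varphi$ maps birationally onto a line in $\Lambda$.
\end{lemma}

\begin{proof}
Put $t = (r-s+1)/2$, so that $a(V) - s > t \ge 1$. Cut $V$ successively by $s$ very general hyperplanes, with intersection $\Lambda$, to obtain $W = \varphi^{-1}(\Lambda)$. Lemma~\ref{lSection} applies at each step and gives $a(W) > t$. By \cite[Theorem 0.2]{BDPP}, a dense open subset of $W$ is covered by irreducible curves $C$ with $(K_W + tL) \cdot C < 0$. By \eqref{eBB}, a general point $p \in W$ then lies on a rational curve $R \subseteq W$ with $L \cdot R < 2$. As $\varphi$ is quasi-finite at $p$, we must have $L \cdot R = 1$.
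\end{proof}

\section{The passage to geometry and deduction of Theorem~\ref{intro-main}}
\label{passage}

Throughout this section $n \ge 12$. We first show that the tuples counted by $N_{n,j}(B)$ are asymmetric.

\begin{lemma}
\label{lGalois}
Let $f, g \in \bQ[X]$ have degree $n$, and suppose that both Galois groups contain $A_n$. Suppose that $\gamma \in \PGL_2(\bC)$ takes five roots of $f$ to roots of $g$. Then $f$ and $g$ are equivalent. If $f = g$, then $\gamma$ is the identity.
\end{lemma}

\begin{proof}
Let $\alpha_1, \ldots, \alpha_n$ and $\beta_1, \ldots, \beta_n$ be the roots of $f$ and $g$, and let $G \le S_n \times S_n$ be the Galois group of $fg$. The subgroup $G_0 = G \cap (A_n \times A_n)$ contains $[G,G]$, so it surjects onto both copies of $A_n$. By Goursat's lemma, either $G_0 = A_n \times A_n$, or we can label the roots so that $G_0$ is the diagonal. When $f = g$, we are in the second case with $\beta_m = \alpha_m$.

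Write $\gamma(\alpha_m) = \beta_{\pi(m)}$ for $m$ in a five-element set $I$. For distinct $m_1, \ldots, m_4 \in I$, we have an equality of cross-ratios
\begin{equation}
\label{eCross}
[\alpha_{m_1}, \ldots, \alpha_{m_4}] = [\beta_{\pi(m_1)}, \ldots, \beta_{\pi(m_4)}].
\end{equation}
No Galois element can move exactly one of these eight entries, because a cross-ratio and three of its entries determine the fourth. This rules out $G_0 = A_n \times A_n$.

So $G_0$ is the diagonal. Suppose that $\pi(m_4) \notin \{m_1, \ldots, m_4\}$. Then the $3$-cycle on $\pi(m_4)$ and two indices not occurring in \eqref{eCross} moves exactly one entry, which is impossible. Hence $\pi$ preserves every four-element subset of $I$, and so it is the identity on $I$. Applying $G_0$ to \eqref{eCross}, we find that $\gamma(\alpha_m) = \beta_m$ for every $m$. This proves the last assertion. Finally, $G$ normalises the diagonal copy of $A_n$, so it also acts diagonally. Therefore $\gamma$ is Galois invariant and lies in $\PGL_2(\bQ)$, and $g^\gamma$ is a rational multiple of $f$.
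\end{proof}

Let $\cX$ be the variety of tuples $(f_1, \ldots, f_j, y)$ in which the $f_i$ are monic of degree $n$ and
\[
y^2 = \Del(f_1) \cdots \Del(f_j).
\]
Forgetting $y$ gives a finite morphism from $\cX$ to the affine space of coefficients. Our main geometric result is the following, which we prove in \S \ref{sec:Fujita}.

\begin{prop}
\label{pFujita}
Let $Y \subseteq \cX_\bC$ be an irreducible closed subvariety containing a point whose tuple $\bof$ is asymmetric. Then
\[
\dim Y \le \frac{j(n+5)}{3} \qquad \text{or} \qquad a(Y) \le \frac{j(4n+11)}{9} + \frac13.
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{MainThm}]
Put $k = \lfloor j(4n+11)/9 + 4/3 \rfloor$. Let $\cS \subset \cX(\bQ)$ be the set of points at which the $f_i$ are integral, pairwise inequivalent, and have Galois groups containing $A_n$. By Lemma~\ref{lGalois}, all of these tuples are asymmetric.

We claim that, for every closed subset $Z \subseteq \cX$ defined over $\bQ$, the set $\cS \cap Z$ has $O_Z(B^k)$ points of height at most $B$. We use induction on $\dim Z$, the case of dimension $0$ being clear. We may replace $Z$ by an irreducible component $Y$ of the Zariski closure of $\cS \cap Z$. As its rational points are dense, $Y$ is geometrically irreducible. By Proposition~\ref{pFujita}, either $k \ge \dim Y$ or $k > a(Y)$. Lemma~\ref{lCount} bounds the points outside a proper closed subset of $Y$, and the induction hypothesis bounds the rest. Taking $Z = \cX$ gives the stated estimate.

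If $j \ge 2$ then the exponent is at most $j(4n+17)/9$, and this is less than $jn/2$ when $n \ge 35$.
\end{proof}

To deduce Theorem~\ref{intro-main}, we need to understand equivalences between typical polynomials. For positive integers $M$ and $N$, let $\cT_{M,N}(B)$ be the set of primitive $f \in \bZ[X]$ of degree $n$ and height at most $B$ such that
\begin{enumerate}[(i)]
\item $|\Del(f)| \ge B^{2n-2}/N$;
\item $p^N \nmid \Del(f)$ for every prime $p \le M$;
\item for every prime $p > M$, the binary form $f$ has no root of multiplicity at least $3$ in $\bP^1(\overline{\bF}_p)$.
\end{enumerate}

\begin{lemma}
\label{lFinite}
There is a finite set of pairs $(\lambda, \gamma)$, depending only on $n$, $M$ and $N$, such that any two equivalent polynomials $f, g \in \cT_{M,N}(B)$ satisfy $g = \lambda f^\gamma$ for one of these pairs.
\end{lemma}

\begin{proof}
Write $g = \lambda f^\gamma$ with $\gamma$ a primitive integer matrix. Then $\gamma$ maps the roots of $g$ to those of $f$.

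Suppose that a prime $p > M$ divides $\det \gamma$. Then $\gamma$ has rank $1$ modulo $p$, so it sends the complement of one residue disc in $\bP^1(\overline{\bQ}_p)$ into a single residue disc. By (iii), at most two roots of $g$ lie in the former disc. Hence $f$ has a root of multiplicity at least $n-2$ modulo $p$, contrary to (iii).

Now let $v$ be the real place or a prime $p \le M$. By (i) and (ii), the forms $f/B$ and $g/B$, or respectively $f$ and $g$, lie in a fixed compact set of separable binary forms over $\bQ_v$. Their roots are therefore uniformly separated in the chordal metric. As $\gamma$ is determined by its values at three roots, it lies in a fixed compact subset of $\PGL_2(\bQ_v)$. The finite places now bound $\det \gamma$, and the real place then bounds the entries of $\gamma$. Lastly, $1/|\lambda|$ is the content of $f^\gamma$, which divides $(\det \gamma)^n$.
\end{proof}

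\begin{proof}[Proof of Theorem~\ref{intro-main}]
Let $\eps > 0$. The polynomials with a triple root form a subvariety of codimension $2$. By Ekedahl's sieve \cite[Theorem 3.3]{Bha2014}, the number of polynomials \eqref{monic} that fail (iii) is $O(B^n/M + B^{n-1})$. Fix $M$ large. The zero set of $\Del$ in $\bZ_p^n$ has measure zero, and $\Del$ has degree $2n-2$ in $a_1, \ldots, a_n$. So we may fix $N$ large enough that, for large $B$, all but $\eps B^n$ of the polynomials \eqref{monic} lie in $\cT_{M,N}(B)$.

We discard three further sets of size $o(B^n)$. The first consists of the $f$ with $G_f \ne S_n$. The second consists of the $f$ occurring in a pair counted by $N_{n,2}(B)$, and it is small by Theorem~\ref{MainThm}. The third consists of the $f$ such that $\lambda f^\gamma$ is monic of degree $n$ for one of the pairs in Lemma~\ref{lFinite} with lower left entry $c \ne 0$. This means that $\lambda c^n f(a/c) = 1$, which holds for $O(B^{n-1})$ polynomials. Call the remaining set $\cT$. For large $B$, it omits at most $2 \eps B^n$ of the polynomials \eqref{monic}.

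The affine group of $\bQ$ acts on monic polynomials by $f(X) \mapsto \lambda^{-n} f(\lambda X + c)$, and this multiplies the discriminant by the square $\lambda^{-n(n-1)}$. Let $\mathfrak A$ be the whole affine group when we count resolvents, and the subgroup with $\lambda = \pm 1$ when we count discriminants. Write $C(B)$ for $Q_n(B)$ or $D_n(B)$ accordingly. The invariant being counted is constant on $\mathfrak A$-orbits. By construction there is a finite set $\Gamma_\eps \subset \mathfrak A$, closed under inversion and independent of $B$, such that any two members of $\cT$ with the same invariant are related by an element of $\Gamma_\eps$.

Say that a polynomial \eqref{monic} is \emph{reduced} if no element of $\Gamma_\eps$ takes it to a lexicographically smaller polynomial that also satisfies \eqref{monic}. This condition is a Boolean combination of finitely many congruences and affine linear inequalities in $a_1, \ldots, a_n$ and $B$. So the number of reduced polynomials is $(\delta_\eps + o(1)) B^n$ for some $\delta_\eps \ge 0$. The smallest polynomial \eqref{monic} in any orbit is reduced, and distinct reduced members of $\cT$ have distinct invariants. Thus
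\[
\delta_\eps - 2 \eps \le \liminf_{B \to \infty} \frac{C(B)}{B^n} \le \limsup_{B \to \infty} \frac{C(B)}{B^n} \le \delta_\eps.
\]
Letting $\eps \to 0$ shows that the limit exists. It is positive because, for any one small $\eps$, we have $C(B) \ge \# \cT / \# \Gamma_\eps$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Gauss}]
Write $R = \# \cR(B)$. By Theorem~\ref{intro-main} and Hilbert's irreducibility theorem, $R \sim c_n' B^n$. The limiting distribution exists by Pellet's formula and the Chebotarev density theorem. Its $k$th moment is $(-1)^{nk} R^{-k/2}$ times the number of $k$-tuples from $\cR(B)$ whose discriminants have square product.

Sort these tuples by the number $j$ of polynomials that occur an odd number of times. If $k$ is even, then those with $j = 0$ number $((k-1)!! + o(1)) R^{k/2}$. The case $j = 1$ does not arise. Distinct members of $\cR(B)$ are inequivalent, so each $j \ge 2$ contributes
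\[
\ll_k N_{n,j}(B) R^{(k-j)/2} = o(R^{k/2})
\]
by Theorem~\ref{MainThm}. The moments therefore converge to those of the standard Gaussian, which is determined by its moments.
\end{proof}

\section{Proof of Proposition~\ref{pFujita}}
\label{sec:Fujita}

Let $Y$ be as in the proposition, and put $r = \dim Y \ge 1$. Let $\varphi \colon V \to \bP^{jn}$ and $L$ be as in \S \ref{slicing}, and let $w$ be the section of $L$ given by the hyperplane at infinity. We prove two inequalities for $a(Y)$. The first is a version, for several polynomials, of Ben-Porath's bound for subvarieties of $\bA^n/A_n$.

\begin{lemma}
\label{lForm}
We have $a(Y) \le jn - r + 2j$.
\end{lemma}

\begin{proof}
We begin with a calculation for one polynomial $F = \prod_{m \le n} (X - \alpha_m)$ with indeterminate roots. For $0 \le e < n$, put
\[
\omega_e = \sum_{m \le n} \frac{\alpha_m^e \, d\alpha_m}{F'(\alpha_m)}.
\]
These forms are symmetric in the roots, and they span the same space as $d\alpha_1, \ldots, d\alpha_n$. For $I \subseteq \{1, \ldots, n\}$, let $\Van(I)$ be the Vandermonde determinant of the $\alpha_m$ with $m \in I$. Let $\Van$ be the full Vandermonde determinant. If $\# I = s$, then
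\[
\prod_{m \in I} F'(\alpha_m) = \pm \frac{\Van \cdot \Van(I)}{\Van(I^c)}.
\]
The coefficient of $\bigwedge_{m \in I} d\alpha_m$ in $\Van \cdot \, \omega_{e_1} \wedge \cdots \wedge \omega_{e_s}$ is therefore
\[
\pm \Van(I^c) \, \frac{\det (\alpha_m^{e_l})_{m \in I, \, l \le s}}{\Van(I)}.
\]
This is a polynomial of degree at most $n-s$ in each $\alpha_m$. So the form $\Van \cdot \, \omega_{e_1} \wedge \cdots \wedge \omega_{e_s}$ is regular on $\bA^n$. On $(\bP^1)^n$, it has a pole of order at most $n-s+2$ along each divisor $\alpha_m = \infty$.

Let $\omega_{i,e}$ be the rational form on $V$ obtained from $\omega_e$ by taking $F = f_i$. This makes sense because $f_i$ is generically separable. The coefficients of the $f_i$ generate a field of transcendence degree $r$, so some $r$ of these forms have non-zero wedge product $\Omega$. Let $r_i$ be the number of them that belong to $f_i$, and put $\eta = y \, \Omega$.

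Choose a generically finite surjection $W \to V$, with $W$ smooth and projective, such that all the roots $\alpha_{i,m}$ of the $f_i$ define morphisms $W \to \bP^1$. On $W$, the function $y$ is, up to sign, the product of the $j$ Vandermonde determinants. The calculation above shows that the polar divisor of $\eta$ on $W$ is at most
\[
\sum_{i \le j} (n - r_i + 2) A_i, \qquad \text{where } A_i = \sum_{m \le n} \alpha_{i,m}^* (\infty).
\]
The coefficients of $w f_i$ are regular sections of $L$, so Gauss's lemma gives $A_i \le \operatorname{div}(w)$ on $W$. Thus $w^{jn-r+2j} \eta$ has regular pullback to $W$.

A top form with a pole of order $b \ge 1$ along a divisor of $V$ has a pole of order $eb - (e-1) \ge 1$ along any divisor of $W$ that lies above it with ramification index $e$. Hence $w^{jn-r+2j} \eta$ is already regular on $V$. It is a non-zero section of $K_V + (jn-r+2j)L$.
\end{proof}

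\begin{lemma}
\label{lSlope}
Put $d = j(n+5)/3$. If $r > d$, then $2a(Y) \le r + 1 + d$.
\end{lemma}

\begin{proof}
Suppose not. Then $s = \lfloor d \rfloor$ satisfies the hypotheses of Lemma~\ref{lLines}. Let $(p,\Lambda)$ be a pair supplied by that lemma, with $p$ lying over a point $(\bof, y) \in Y$ such that $\bof$ is asymmetric. The line in $\Lambda$ has the form $\bof + t \bog$ with $\bog \ne 0$. It lifts birationally to a curve through $p$, on which $y$ is a rational function of $t$. Thus $\bog \in \cM(\bof)$.

The condition that $\cM(\bof)$ contains a non-zero vector parallel to $\Lambda$ is constructible in $(p,\Lambda)$, and it holds on a dense set. So for a general $\bof$, the cone $\cM(\bof)$ has non-zero intersection with a general linear subspace of codimension $s$. It follows that $\dim \cM(\bof) \ge s+1 > d$. This contradicts Theorem~\ref{PencilMain}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pFujita}]
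If $r > j(n+5)/3$, then adding the bounds in Lemmas~\ref{lForm} and \ref{lSlope} gives
\[
3a(Y) \le jn + 2j + 1 + \frac{j(n+5)}{3} = \frac{j(4n+11)}{3} + 1. \qedhere
\]
\end{proof}

\section{Pencil estimates}
\label{sec:pencils}

We now prove Theorem~\ref{PencilMain}. Fix an asymmetric tuple $\bof$ and an irreducible component $\cM$ of $\cM(\bof)$. Since $\Del$ is homogeneous of even degree, $\bog$ lies in $\cM(\bof)$ if and only if $\prod_i \Del(g_i - \tau f_i)$ is a square in $\bC[\tau]$. In particular, $\cM$ is invariant under the connected group of maps $\bog \mapsto c \bog + c' \bof$ with $c \ne 0$.

Let $C = C_1 \sqcup \cdots \sqcup C_j$ be a disjoint union of projective lines. We identify $\bog$ with the rational function $\psi$ on $C$ whose restriction to $C_i$ is $\psi_i = g_i/f_i$. The poles of $\psi_i$ are simple, and they form a subset $Z_i$ of the roots of $f_i$. Put $n_i = \# Z_i \le n$.

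Ignore for a moment the components on which $\psi$ is constant. For $\tau \in \bC$, let
\[
R_\tau = \sum_{\psi(P) = \tau} (e_P - 1) P
\]
be the ramification divisor above $\tau$, regarded as a subscheme of $C$. The local monodromy of the roots of $\prod_i (g_i - \tau f_i)$ has sign $(-1)^{\deg R_\tau}$. The square condition therefore says that
\begin{equation}
\label{eEven}
\deg R_\tau \text{ is even for every } \tau.
\end{equation}
There is no ramification above $\infty$. So if $n_i \ge 1$, then the $R_\tau$ have total degree $2n_i - 2$ on $C_i$.

Let $\cA$ be the ring of rational functions on $C$ that are regular along every $R_\tau$ and restrict to a constant on every $R_\tau$. Take $\psi$ to be a general point of $\cM$, and let
\[
U \subseteq \bigoplus_{i \le j} \mathscr L(Z_i)
\]
be the tangent space to $\cM$ at $\psi$. By the invariance noted above, $U$ contains $1$ and $\psi$. Our task is to bound $\dim U$.

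\begin{lemma}
\label{lTangent}
We have $U \subseteq \cA$.
\end{lemma}

\begin{proof}
Near a general point of $\cM$, the sets $Z_i$ and the ramification profile are constant. The branch values and ramification points therefore vary holomorphically. Along an arc in $\cM$ with parameter $s$, and in a local coordinate $z$ near a point $P$ of $R_\tau$, we can write
\[
\psi_s(z) = \tau(s) + (z - P(s))^{e_P} h_s(z).
\]
The derivative at $s = 0$ is congruent to $\tau'(0)$ modulo $(z - P)^{e_P - 1}$, and this constant is the same for all $P$ in $R_\tau$.
\end{proof}

Let $U_i$ be the restriction of $U$ to $C_i$. It contains $1$ and $\psi_i$, so it is a base point free subspace of $H^0(\cO(Z_i))$. It thus defines a morphism $\Phi_i \colon C_i \to \bP(U^*)$. Let $J$ be the set of $i$ such that $n_i \ge 5$ and $\Phi_i$ is birational onto its image.

\begin{lemma}
\label{lComponents}
If $i \notin J$, then $\dim U_i \le n/3 + 1$. The curves $\Phi_i(C_i)$ with $i \in J$ are pairwise distinct.
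\end{lemma}

\begin{proof}
If $n_i \le 4$, then $\dim U_i \le 5 \le n/3 + 1$. Otherwise let $e$ be the degree of $\Phi_i$ onto its image, so that $\dim U_i \le n_i/e + 1$. If $e = 2$, then the covering involution preserves $\psi_i$ and hence permutes $Z_i$. This contradicts asymmetry. So $i \notin J$ forces $e \ge 3$.

If $\Phi_i(C_i) = \Phi_l(C_l)$ for distinct $i,l \in J$, then $\gamma = \Phi_l^{-1} \circ \Phi_i$ is a M\"obius transformation with $\psi_i = \psi_l \circ \gamma$. It takes $Z_i$ to $Z_l$, again contradicting asymmetry.
\end{proof}

For $I \subseteq J$, let $K_I$ be the space of functions in $U$ that vanish identically on each $C_i$ with $i \notin I$. Put $K = K_J$. Let $\cE$ be the space of functions in $\cA \cap \bigoplus_i \mathscr L(2Z_i)$ that vanish identically on each $C_i$ with $i \notin J$. Since $\cA$ is a ring, all products of an element of $U$ with an element of $K$ lie in $\cE$.

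\begin{lemma}
\label{lUpper}
We have
\[
\dim \cE \le \sum_{i \in J} (n_i + 2), \qquad \dim K_I \le \sum_{i \in I} \Bigl( \frac{n_i}{2} + 1 \Bigr).
\]
\end{lemma}

\begin{proof}
An element of $\cE$ can be non-zero on $R_\tau$ only if $R_\tau$ lies entirely on the components indexed by $J$. By \eqref{eEven}, there are at most $\sum_{i \in J} (n_i - 1)$ such branch values. The functions in $\mathscr L(2Z_i)$ that vanish on the whole ramification divisor of $\psi_i$ form a space of dimension $3$. This gives the first bound.

For the second, choose a function $x$ on $C$ that has degree $1$ on each component, and that takes distinct finite values at the ramification points. By \eqref{eEven}, it is not constant on any non-empty $R_\tau$. Suppose that $u$ and $xu$ both lie in $K_I$. Both are constant on $R_\tau$, so $u$ vanishes on $R_\tau$ for every $\tau$. For $i \in I$ this gives $2n_i - 2 > n_i$ zeros on $C_i$, whence $u = 0$. Therefore the sum $K_I + xK_I$ is direct. It lies in a space of dimension $\sum_{i \in I} (n_i + 2)$.
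\end{proof}

We now bound the space of products from below. Let $h$ be a general element of $U$. For $i \in J$, its zeros on $C_i$ form a set $\Gamma_i$ of $n_i$ distinct points, disjoint from $Z_i$. Put $\Gamma = \bigcup_{i \in J} \Gamma_i$. Call a subset of $\Gamma$ \emph{independent} if evaluation at its points gives linearly independent functionals on $K$, and let $\rk$ be the rank function of this matroid.

\begin{lemma}
\label{lUniform}
Whether $A \subseteq \Gamma$ is independent depends only on the numbers $\#(A \cap \Gamma_i)$.
\end{lemma}

\begin{proof}
It is enough to show that the monodromy group of $\Gamma$, as $h$ varies, is $\prod_{i \in J} S_{n_i}$. For then the variety of pairs consisting of $h$ and a labelling of $\Gamma$ is irreducible, and independence of a labelled subset is an open condition on it.

By Harris's uniform position theorem \cite[Chapter III, \S 1]{ACGH}, the monodromy group surjects onto each $S_{n_i}$. The curves $\Phi_i(C_i)$ are distinct and are not lines. By biduality, their dual varieties are distinct hypersurfaces, none of which is a hyperplane. A general hyperplane tangent to $\Phi_i(C_i)$ is thus simply tangent at one point, and transverse to all of the curves elsewhere. A small loop around it gives a transposition of $\Gamma_i$ that fixes all other points of $\Gamma$. The conjugates of this transposition generate the factor $S_{n_i}$.
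\end{proof}

\begin{lemma}
\label{lLower}
We have $\dim \cE \ge 3 \dim K - 3 \# J$.
\end{lemma}

\begin{proof}
Put $m_i = \lceil n_i/2 \rceil$. By the matroid intersection theorem \cite{Edm}, the largest size of an independent set that has at most $m_i$ points in each $\Gamma_i$ is
\begin{equation}
\label{eRado}
\min_{I \subseteq J} \Bigl( \rk \bigcup_{i \in J \setminus I} \Gamma_i + \sum_{i \in I} m_i \Bigr).
\end{equation}
A function in $K$ that vanishes on $\Gamma_i$ is a constant multiple of $h$ on $C_i$. Hence
\[
\rk \bigcup_{i \in J \setminus I} \Gamma_i \ge \dim K - \dim K_I - \#(J \setminus I).
\]
By Lemma~\ref{lUpper}, the minimum \eqref{eRado} is at least $\dim K - \# J$. So there is an independent set having $b_i$ points in $\Gamma_i$, where
\[
b_i \le m_i, \qquad \sum_{i \in J} b_i \ge \dim K - \# J.
\]
By Lemma~\ref{lUniform}, every set with at most $b_i$ points in each $\Gamma_i$ is independent.

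As $2m_i - 1 \le n_i$, we can choose $\Sigma \subseteq \Gamma$ with $\max\{2b_i - 1, 0\}$ points in each $\Gamma_i$. Given $P \in \Sigma$, split $\Sigma \setminus \{P\}$ into sets $A'$ and $A''$ such that $A' \cup \{P\}$ and $A'' \cup \{P\}$ each have at most $b_i$ points in each $\Gamma_i$. Both of these sets are independent. There are therefore $u', u'' \in K$ that vanish on $A'$ and $A''$ respectively, and not at $P$. The product $u'u'' \in \cE$ vanishes at every point of $\Sigma$ except $P$.

It follows that the restriction of $\cE$ to $\Gamma$ has rank at least
\[
\# \Sigma \ge 2 \dim K - 3 \# J.
\]
The kernel of this restriction contains $hK$, which has dimension $\dim K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{PencilMain}]
Lemmas~\ref{lUpper} and \ref{lLower} give $\dim K \le \# J \cdot (n+5)/3$. By Lemma~\ref{lComponents},
\[
\dim \cM = \dim U \le \dim K + \sum_{i \notin J} \dim U_i \le \frac{j(n+5)}{3}. \qedhere
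\]
\end{proof}

\section{The non-monic setting}
\label{nm}

Define $\tilde N_{n,j}(B)$ in the same way as $N_{n,j}(B)$, but allowing all integer polynomials of degree $n$ and height at most $B$.

\begin{thm}
\label{MainNM}
For $n \ge 12$ and $j \ge 1$, we have
\[
\tilde N_{n,j}(B) \ll_{n,j} B^{j(4n+17)/9 + 5/3}.
\]
\end{thm}

\begin{proof}
We now let the leading coefficients vary in the definition of $\cX$. Neither Lemma~\ref{lGalois} nor the proof of Lemma~\ref{lSlope} uses monicity, so only Lemma~\ref{lForm} has to be modified.

Let $\ell_i$ be the section of $L$ such that $\ell_i/w$ is the leading coefficient of $f_i$, and let $F_i$ be the monic multiple of $f_i$. Let $r'$ be the transcendence degree of the field generated by the coefficients of the $F_i$. Choose a set $I$ of $r - r' \le j$ indices such that the functions $\ell_i/w$ with $i \in I$ raise this transcendence degree to $r$. Form a non-zero wedge product $\Omega$ of $r'$ of the forms $\omega_{i,e}$ attached to the $F_i$, with $r_i$ of them belonging to $F_i$. Put
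\[
\eta = y \prod_{i \le j} (w/\ell_i)^{n-1} \cdot \Omega \wedge \bigwedge_{i \in I} d \log (\ell_i/w).
\]
The function in front of $\Omega$ is, up to sign, the product of the Vandermonde determinants. Gauss's lemma now gives $A_i \le \operatorname{div}(\ell_i)$. The last wedge product has at worst simple poles, supported on the zeros of $w \prod_{i \in I} \ell_i$. As before, it follows that
\[
w \prod_{i \in I} \ell_i \cdot \prod_{i \le j} \ell_i^{\, n - r_i + 2} \cdot \eta
\]
is regular on $V$. Hence
\[
a(Y) \le 1 + (r - r') + (jn - r' + 2j) \le jn - r + 4j + 1.
\]
Combining this with Lemma~\ref{lSlope}, we find that either $r \le j(n+5)/3$ or $a(Y) \le j(4n+17)/9 + 2/3$. We conclude as in the proof of Theorem~\ref{MainThm}.
\end{proof}

This has the following consequence for number fields.

\begin{thm}
\label{Fields}
Let $n \ge 41$, and let $X$ be sufficiently large. Then there are
\[
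\gg_n X^{1/2 + 1/(n-1)}
\]
squarefree integers $D$ with $|D| \le X$ that are discriminants of $S_n$-fields of degree $n$. For each such $D$, the field $\bQ(\sqrt D)$ has an $A_n$-extension that is unramified at all finite primes.
\end{thm}

\begin{proof}
Bhargava, Shankar and Wang \cite{BSW} show that a positive proportion of integral binary $n$-ic forms, ordered by height, have squarefree discriminant. Such a form is primitive and has no triple root modulo any prime. So if $N$ is a sufficiently large constant, then $\cT_{1,N}(B)$ contains $\gg B^{n+1}$ polynomials with squarefree discriminant and Galois group $S_n$.

By Theorem~\ref{MainNM},
\[
\tilde N_{n,2}(B) \ll B^{(8n+49)/9} = o(B^{n+1}).
\]
We may therefore discard the polynomials that occur in a pair counted by $\tilde N_{n,2}(B)$. Any two of the remaining polynomials with the same discriminant are equivalent. By Lemma~\ref{lFinite}, each discriminant then occurs $O(1)$ times. This leaves $\gg B^{n+1}$ distinct squarefree integers $\Del(f)$, all of size $O(B^{2n-2})$. Take $B$ to be a small constant multiple of $X^{1/(2n-2)}$.

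The field $\bQ[X]/(f)$ contains an order of discriminant $\Del(f)$ \cite{BM}. As $\Del(f)$ is squarefree, it is the discriminant of the field. Every non-trivial inertia group at a finite prime of the splitting field is then generated by a transposition \cite{Kon}. Such a group meets $A_n$ trivially, so the splitting field is unramified over $\bQ(\sqrt{\Del(f)})$ at all finite primes.
\end{proof}

\end{document}
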